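\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bA}{\mathbb A}
\newcommand{\bS}{\mathbb S}
\newcommand{\bX}{\mathbb X}
\newcommand{\h}{\mathfrak h}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\sA}{\mathsf A}
\newcommand{\ii}{\mathrm i}
\newcommand{\tl}{\triangleleft}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Randomly coupled Navier--Stokes equations]{Mean Field Limit of Randomly Coupled Navier--Stokes Equations and Kraichnan's Direct Interaction Approximation}
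\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ stochastic Navier--Stokes equations on the torus that interact through the transport term with random coefficients. This is the random coupling model, for which Kraichnan predicted in 1961 that the limit $N\to\infty$ is described by his direct interaction approximation (DIA). We prove the prediction in every dimension $d\ge2$, for every positive viscosity, on every finite time interval, and for all homogeneous Gaussian data of finite energy. We first show that the DIA equations, and the associated mean field SPDE with memory, are globally well posed. We then show that, with probability tending to one, the interacting system has a regular solution and no other Leray--Hopf solution, and that its empirical law converges in a Wasserstein metric on path space to the law of the mean field SPDE. The limit does not depend on the distribution of the couplings. No Galerkin truncation, smallness or hyperviscosity is used. As applications we obtain the convergence of energy spectra and the mode coupling equations for interacting Burgers equations.
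\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}
A mean field limit replaces a large interacting system by one equation whose coefficients depend on the law of its own solution \cite{Sz}. For fluids this is the closure problem of turbulence: the moment equations of the Navier--Stokes system do not close, and one looks for a related system for which they do.

The classical proposal is Kraichnan's random coupling model \cite{K61}. In the real symmetric form used in later accounts (see \cite{Ey,FLB,MW}), it consists of $N$ velocity fields solving
\begin{equation}\label{sys}
dX^{N,a}_t=\Big\{\nu\Delta X^{N,a}_t-\frac1N\sum_{b,c=1}^NJ_{abc}\,\Pi\big(X^{N,b}_t\cdot\nabla X^{N,c}_t\big)\Big\}dt+dW^a_t,\qquad 1\le a\le N.
\end{equation}
Here $\Pi$ is the Leray projection, the $W^a$ are independent Wiener processes, and $J$ is a symmetric array of independent centred random numbers, constant in time. The interaction kernel is the Navier--Stokes nonlinearity itself, and it conserves the total energy.

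By summing a formal perturbation series, Kraichnan found that as $N\to\infty$ the covariance of \eqref{sys} should solve the equations of the direct interaction approximation (DIA), which he had introduced in \cite{K59}. The DIA is the starting point of the two-point closures of turbulence theory and the prototype of mode coupling theory \cite{BCKM}. Its identification with \eqref{sys} is the standard argument that it produces nonnegative energy spectra. To our knowledge, neither this identification nor the global solvability of the DIA equations has been proved for the Navier--Stokes nonlinearity.

\subsubsection{Finite-dimensional case}
When each particle has finitely many degrees of freedom, limits of this kind belong to dynamical mean field theory. Ben Arous, Dembo and Guionnet \cite{BDG} derived closed equations for the correlation and response of spherical $p$-spin dynamics. Guionnet and Mazza \cite{GM} studied scalar equations of Kraichnan's type. For iterations driven by Gaussian matrices and tensors, the limit can be found by Gaussian conditioning \cite{BM,Bo,EMS}, and flows can be treated by time discretization \cite{CCM}. Universality results are given in \cite{BLM,JP}. These are the closest rigorous results we know. Their estimates depend on the dimension of a particle, so for fluids they could at most apply to a fixed Galerkin truncation.

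\subsubsection{Infinite-dimensional case}
Hong, Li and Liu \cite{HLL} developed a variational theory of mean field SPDEs with nonlinear kernels. They proved convergence of empirical laws on path space under local monotonicity conditions, and Hong, Liu and Yang \cite{HLY} obtained rates. Large $N$ limits of singular Allen--Cahn systems and their invariant measures are studied in \cite{SSZZ,DS}. In the hydrodynamic example of \cite{HLL}, the copies interact linearly through their empirical mean, the transport term satisfies estimates of two-dimensional type, and the conclusion is tightness together with a description of the limit points.

System \eqref{sys} lies outside these theories for two reasons. First, its drift is not a function of the empirical law. The interaction is a sum of $N^2$ terms of size $1/N$, and it survives in the limit as a new noise and a memory term. Second, for $d\ge3$ there is no local monotonicity, and the system contains the usual Navier--Stokes equations as an invariant subsystem (Remark \ref{contains}).

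\subsection{Main results}
Fix $d\ge2$, $\nu>0$ and $T>0$. Let the initial data and the noises be independent, Gaussian and homogeneous, with finite energy. We prove three statements.
\begin{enumerate}
\item The DIA equations have a unique solution on $[0,T]$. It gives the covariance of the unique solution of a mean field SPDE (Theorem \ref{th1}).
\item With probability tending to one, \eqref{sys} has a regular solution on $[0,T]$, and every Leray--Hopf solution equals it. For Gaussian couplings the exceptional probability is exponentially small in $N$ (Theorem \ref{th2}).
\item The empirical law of \eqref{sys} converges to the law of the mean field SPDE in the Wasserstein metric over $C([0,T];L^2)\cap L^2([0,T];H^1)$ (Theorem \ref{th3}).
\end{enumerate}

The proof treats \eqref{sys} as one Navier--Stokes equation with values in $\R^N$, where $J$ defines a commutative, nonassociative product whose norm is bounded uniformly in $N$. We show that these algebras converge to an explicit algebra $\h$ spanned by binary trees, and we solve the same equation with values in $\h$. Translations act on $\h$ by isometries, so the solution $U$ satisfies
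\[
\|U(t)\|_{L^\infty(\T^d;\h^d)}=\|U(t)\|_{L^2(\T^d;\h^d)}.
\]
The energy therefore controls a norm that guarantees regularity, in every dimension. An algebraic identity in $\h$ gives the DIA equations, and a stability estimate carries regularity from $N=\infty$ back to large finite $N$.

Several ingredients come from earlier work. The convergence of the algebras combines Gaussian conditioning \cite{BM,Bo} with a tensor version of Trotter's tridiagonalization \cite{Tr}, and universality follows from tree counting as in \cite{BLM,JP}. The algebra $\h$ is an analogue of the full Fock space; see \cite{BB} for freeness of tensors. The limiting Langevin equation was proposed in \cite{K70,Le}. Global regularity for a Markovian closure was proved in \cite{BPFS}. Deducing regularity from an approximate solution is a known device; see \cite{CCRT}.

Section \ref{s2} states the results and Section \ref{s3} gives applications. Section \ref{s4} proves well-posedness of the limit, and Section \ref{s5} proves the mean field limit. The Appendix contains two deterministic lemmas.

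\section{Preliminaries and main results}\label{s2}

\subsection{Definitions and notations}
Let $\T^d=(\R/2\pi\mathbb Z)^d$, with Lebesgue measure normalized to mass one, and write $u=\sum_k\hat u(k)e^{\ii k\cdot x}$. Wave vectors $k,p,q$ range over $\mathbb Z^d\setminus\{0\}$. Repeated coordinate indices are summed. Put
\[
\Pi(k)=I-\frac{kk^{\top}}{|k|^2},\qquad P_{ijl}(k)=k_j\Pi_{il}(k)+k_l\Pi_{ij}(k).
\]
For matrices, $\|\cdot\|$ is the Frobenius norm and ${}^\dagger$ is the adjoint. Let $\mathbb H$ be the space of real divergence-free fields in $L^2(\T^d;\R^d)$ with mean zero, and set
\[
\mathbb V=\mathbb H\cap H^1,\qquad \bS=C([0,T];\mathbb H)\cap L^2([0,T];\mathbb V),\qquad \varrho=d+4.
\]
The quadratic Wasserstein distance over $\bS$ is denoted by $\mathcal W_{2,\bS}$. Constants implied by $\lesssim$ may depend on $d,\nu,T$ and on the data below, but not on $N$.

We make two assumptions.
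\begin{enumerate}
\item[$(\mathbf A_1)$] The array $(J_{abc})_{a,b,c\le N}$ is symmetric in its indices, and its law is invariant under permutations of $\{1,\dots,N\}$. The entries with $a\le b\le c$ are independent, centred and subgaussian, with a constant independent of $N$. Those with $a<b<c$ have variance one.
\item[$(\mathbf A_2)$] The pairs $(X^a_0,W^a)$ are independent of $J$ and are independent copies of a pair $(X_0,W)$. Here $X_0$ is a centred Gaussian element of $\mathbb H$, $W$ is an independent Wiener process in $\mathbb H$, and
\[
\E\hat X_0(k)\hat X_0(k')^\dagger=\delta_{kk'}C_0(k),\qquad \E\hat W_t(k)\hat W_t(k')^\dagger=t\,\delta_{kk'}Q(k),
\]
with $\sum_k\Tr(C_0(k)+Q(k))<\infty$.
\end{enumerate}
The case $Q=0$ is allowed. Random signs satisfy $(\mathbf A_1)$. So does the \emph{Gaussian ensemble} $J_{abc}=6^{-1/2}\sum_{\pi\in S_3}G_{\pi(a,b,c)}$, where the $G_{abc}$ are independent standard normal variables. The law of this ensemble is invariant under $O(N)$.

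\subsection{Well-posedness of the mean field equation}
Let $C(k,t,s)$, for $s,t\in[0,T]$, and $R(k,t,s)$, for $0\le s\le t\le T$, be complex $d\times d$ matrices that are continuous in $(t,s)$. We call $C$, respectively $R$, \emph{admissible} if the corresponding function
\[
[C](t,s)=\sum_k\|C(k,t,s)\|,\qquad [R](t,s)=\sup_k\big(1+|k|\sqrt{t-s}\big)\|R(k,t,s)\|
\]
is bounded. Define
\begin{align}
F_{ii'}(k,t,s)&=\tfrac12P_{ijl}(k)P_{i'j'l'}(k)\sum_{p+q=k}C_{jj'}(p,t,s)\,C_{ll'}(q,t,s),\label{F}\\
M_{ii'}(k,t,s)&=-P_{ijl}(k)\sum_{p+q=k}R_{jj'}(p,t,s)\,P_{j'i'l'}(p)\,C_{ll'}(q,t,s).\label{M}
\end{align}
Directly from these definitions,
\begin{equation}\label{MF}
\|M(k,t,s)\|\lesssim\frac{|k|}{\sqrt{t-s}}\,[C](t,s)[R](t,s),\qquad \sum_k\frac{\|F(k,t,s)\|}{|k|^2}\lesssim[C](t,s)^2 .
\end{equation}
The \emph{DIA equations}, in integrated form and with the argument $k$ suppressed, are
\begin{align}
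R(t,s)&=e^{-\nu|k|^2(t-s)}\Pi(k)+\int_s^t\!\!\int_s^{t'}e^{-\nu|k|^2(t-t')}M(t',r)R(r,s)\,dr\,dt',\label{DR}\\
C(t,s)&=R(t,0)C_0R(s,0)^\dagger+\int_0^{t\wedge s}R(t,r)QR(s,r)^\dagger dr\notag\\
&\quad+\int_0^t\!\!\int_0^sR(t,r)F(r,r')R(s,r')^\dagger dr'\,dr.\label{DC}
\end{align}
Differentiating in $t>s$ gives Kraichnan's form:
\begin{align*}
(\partial_t+\nu|k|^2)R(t,s)&=\int_s^tM(t,r)R(r,s)dr,\\
(\partial_t+\nu|k|^2)C(t,s)&=\int_0^tM(t,r)C(r,s)dr+\int_0^sF(t,r)R(s,r)^\dagger dr.
\end{align*}

By Lemma \ref{resp} below, \eqref{DR} determines $R$ from $C$. Hence $M$ and $F$ are functions of $C$ alone, and the following is a mean field equation:
\begin{equation}\label{mf}
d\hat X_t(k)=\Big\{-\nu|k|^2\hat X_t(k)+\int_0^tM(k,t,s)\hat X_s(k)ds+\hat\eta_t(k)\Big\}dt+d\hat W_t(k).
\end{equation}

\begin{definition}
A solution of \eqref{mf} is a process $X$ with paths in $\bS$ and initial value $X_0$, such that:
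\begin{enumerate}
\item[(i)] $\E\hat X_t(k)\hat X_s(k')^\dagger=\delta_{kk'}C(k,t,s)$ for an admissible $C$;
\item[(ii)] equation \eqref{mf} holds for every $k$, where $\eta$ is a real centred Gaussian field, independent of $(X_0,W)$, with $\E\hat\eta_t(k)\hat\eta_s(k')^\dagger=\delta_{kk'}F(k,t,s)$, and $M,F$ are computed from $C$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{th1}
Suppose that $(\mathbf A_2)$ holds. For every $d\ge2$, $\nu>0$ and $T>0$, equations \eqref{DR}--\eqref{DC} have exactly one admissible solution $(C,R)$. Equation \eqref{mf} has a solution, and its law $\Gamma$ is unique. This solution is Gaussian with covariance $C$, so each $C(k,\cdot,\cdot)$ is a positive semidefinite kernel. Moreover,
\begin{equation}\label{energy}
\sum_k\Tr C(k,t,t)+2\nu\int_0^t\sum_k|k|^2\Tr C(k,s,s)\,ds=\sum_k\Tr\big(C_0(k)+tQ(k)\big).
\end{equation}
\end{theorem}

\subsection{Mean field limit}
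Let
\[
z_t=e^{\nu t\Delta}X_0+\int_0^te^{\nu(t-s)\Delta}dW_s,
\]
and define $z^a$ in the same way from $(X_0^a,W^a)$. Standard estimates for the heat equation give $z\in L^2(\Omega;\bS)$. The field $z$ is Gaussian with bounded pointwise variance, so it also lies in $L^\varrho([0,T]\times\T^d)$ almost surely. We define solutions pathwise, as in \cite{FR}.

\begin{definition}
Fix a realization of $J$ and $(z^a)$.
\begin{enumerate}
\item[(i)] A \emph{regular solution} of \eqref{sys} is a family $X^a\in L^\varrho([0,T]\times\T^d;\R^d)$ with
\[
X^a_t=z^a_t-\frac1N\sum_{b,c}J_{abc}\int_0^te^{\nu(t-s)\Delta}\Pi\Div(X^b_s\otimes X^c_s)\,ds .
\]
\item[(ii)] A \emph{Leray--Hopf solution} is a family $X^a=z^a+v^a$ that solves \eqref{sys} in the sense of distributions, where $v^a\in L^\infty([0,T];\mathbb H)\cap L^2([0,T];\mathbb V)$ is weakly continuous, $v^a_0=0$, and for all $t$
\[
\sum_a\Big(\tfrac12\|v^a_t\|_{L^2}^2+\nu\int_0^t\|\nabla v^a_s\|_{L^2}^2ds\Big)\le\frac1N\sum_{a,b,c}J_{abc}\int_0^t\!\!\int_{\T^d}X^b_j\,z^c_l\,\partial_jv^a_l\,dx\,ds .
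\]
\end{enumerate}
\end{definition}

Since $\varrho>d+2$, regular solutions belong to the Prodi--Serrin class. They are unique by Lemma \ref{stab}. Let $\Omega_N$ be the event that a regular solution exists on $[0,T]$. Denote the solution by $(X^{N,a})$, and set $X^{N,a}=0$ outside $\Omega_N$. By Lemma \ref{stab}, $\Omega_N$ corresponds to an open set of data on which the solution is continuous, so these objects are measurable.

\begin{theorem}\label{th2}
Suppose that $(\mathbf A_1)$ and $(\mathbf A_2)$ hold. For every $d\ge2$, $\nu>0$ and $T>0$ we have $\PP(\Omega_N)\to1$ as $N\to\infty$. On $\Omega_N$, the regular solution is the only Leray--Hopf solution. For the Gaussian ensemble there is $c>0$ such that $\PP(\Omega_N^c)\le e^{-cN}$ for all large $N$.
\end{theorem}

\begin{theorem}\label{th3}
Under the same assumptions, the empirical law $\mathcal S^N=\frac1N\sum_a\delta_{X^{N,a}}$ satisfies
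\[
\mathcal W_{2,\bS}(\mathcal S^N,\Gamma)\longrightarrow0\quad\text{in probability as }N\to\infty .
\]
\end{theorem}

By Theorem \ref{th2}, the same limit holds for any choice of Leray--Hopf solutions.

\begin{remark}\label{contains}
Let $J\ne0$, and let $x$ maximize $\sum J_{abc}x^ax^bx^c$ on the unit sphere. Then $N^{-1}\sum_{b,c}J_{abc}x^bx^c=\kappa x^a$ for some $\kappa>0$. Hence $X^a=\kappa^{-1}x^aw$ solves the unforced system exactly when $w$ solves the Navier--Stokes equations. Theorem \ref{th2} concerns typical data and says nothing about these special solutions.
\end{remark}

\begin{remark}
The viscosity and the time horizon are fixed before $N\to\infty$, and we do not obtain a rate in Theorem \ref{th3}. The results do not address how well the DIA approximates a single Navier--Stokes equation.
\end{remark}

\section{Applications}\label{s3}

\subsection{Energy spectra and propagation of chaos}
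Let
\[
C^N(k,t,s)=\frac1N\sum_a\hat X^{N,a}_t(k)\hat X^{N,a}_s(k)^\dagger .
\]
The next statement is Kraichnan's prediction in its original terms.

\begin{corollary}
Under $(\mathbf A_1)$ and $(\mathbf A_2)$, the following limits hold in probability:
\[
\sup_{s,t\le T}\sum_k\|C^N(k,t,s)-C(k,t,s)\|\to0,
\]
\[
\int_0^T\!\sum_k|k|^2\,\|C^N(k,t,t)-C(k,t,t)\|\,dt\to0.
\]
For each fixed $n$, the law of $(X^{N,1},\dots,X^{N,n})$ converges weakly to $\Gamma^{\otimes n}$.
\end{corollary}

\begin{proof}
Take an optimal coupling of $\mathcal S^N$ and $\Gamma$. By the Cauchy--Schwarz inequality and Parseval's identity, both quantities are at most a constant times $w(w+m)$, where $w=\mathcal W_{2,\bS}(\mathcal S^N,\Gamma)$ and $m^2=\int\|u\|_{\bS}^2\,\Gamma(du)$. The fields $X^{N,a}$ are exchangeable, so the last assertion follows from the equivalence of chaos and convergence of empirical laws \cite[Proposition 2.2]{Sz}.
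\end{proof}

\subsection{Interacting Burgers equations}
On $\T^1$, consider
\begin{equation}\label{burg}
dX^{N,a}_t=\Big\{\nu\partial_x^2X^{N,a}_t-\frac1N\sum_{b,c}J_{abc}\,\partial_x\big(X^{N,b}_tX^{N,c}_t\big)\Big\}dt+dW^a_t.
\end{equation}
Take $\Pi=1$, and let $\mathbb H$ consist of all functions in $L^2$ with mean zero. Then \eqref{F} and \eqref{M} become the mode coupling kernels
\[
F(k)=2k^2\sum_{p+q=k}C(p)C(q),\qquad M(k)=-4k\sum_{p+q=k}p\,R(p)C(q).
\]

\begin{corollary}
Theorems \ref{th1} and \ref{th3}, and the bounds on $\PP(\Omega_N)$ in Theorem \ref{th2}, hold for \eqref{burg}.
\end{corollary}

\begin{proof}
The proofs of these statements use incompressibility only through the identity $b(v,v,v)=0$, in the notation of Section \ref{alg}. In one dimension this identity follows from $\theta(v,v,\partial_xv)=\frac13\partial_x\theta(v,v,v)$.
\end{proof}

\section{Proof of well-posedness}\label{s4}

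We first write the Navier--Stokes equations with values in an algebra. We then construct the limiting algebra, solve the equation in it, and derive the DIA equations from the solution.

\subsection{Equations with values in an algebra}\label{alg}
An \emph{algebra of size at most $K$} is a separable real Hilbert space $\bA$ with a symmetric trilinear form $\theta$ such that $|\theta(x,y,w)|\le K|x||y||w|$. Its product is defined by $\la x*y,w\ra=\theta(x,y,w)$. For fields with values in $\bA^d$, put
\[
(u\circledast v)_{jl}=\tfrac12(u_j*v_l+u_l*v_j),\qquad \cD f(t)=\int_0^te^{\nu(t-s)\Delta}f(s)\,ds,
\]
\[
\cB(u,v)=-\cD\,\Pi\Div(u\circledast v),\qquad b(u,v,w)=\int_{\T^d}\theta(u_j,v_l,\partial_jw_l)\,dx .
\]
Since $\theta(u_j,v_l,\partial_jv_l)=\frac12\la u_j,\partial_j(v_l*v_l)\ra$, we have
\begin{equation}\label{cancel}
b(u,v,v)=0\qquad\text{if }\Div u=0.
\end{equation}
By mollification, this holds whenever $v\in H^1$, $u\in L^{r}$ and $v\in L^{r'}$ with $1/r+1/r'=1/2$.

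We write $\bX=L^\varrho([0,T]\times\T^d;\bA^d)$. We also use the energy estimate for the heat equation,
\begin{equation}\label{heat}
\|\cD\,\Pi\Div g\|_{\bS}\lesssim\|g\|_{L^2([0,T]\times\T^d)},
\end{equation}
which holds for Hilbert space valued $g$ as well.

Let $\bA_N$ be $\R^N$ with
\[
\la x,y\ra=\frac1N\sum_ax^ay^a,\qquad (x*y)^a=\frac1N\sum_{b,c}J_{abc}x^by^c .
\]
Put $z^N=(z^a)_{a\le N}$. A regular solution of \eqref{sys} is exactly a solution $u\in\bX$ of $u=z^N+\cB(u,u)$ in the algebra $\bA_N$.

\subsection{The limiting algebra and its global solution}
For a Hilbert space $E$, let $S^2E$ be its symmetric square, normalized by
\[
\la x\odot y,x'\odot y'\ra=\la x,x'\ra\la y,y'\ra+\la x,y'\ra\la y,x'\ra .
\]
Let $\h_0\subset L^2(\Omega)$ be the real Gaussian space generated by $(X_0,W)$. Set $E_0=\h_0$ and $E_{n+1}=\h_0\oplus S^2E_n$. By induction $E_n\subset E_{n+1}$. The completion $\h$ of $\bigcup_nE_n$ satisfies
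\[
\h=\h_0\oplus S^2\h .
\]
We make $\h$ an algebra of size at most $3\sqrt2$ by setting
\[
\theta(x,y,w)=\la x\odot y,w\ra+\la y\odot w,x\ra+\la w\odot x,y\ra .
\]
Define $x\tl y$ by $\la x\tl y,w\ra=\la x,y\odot w\ra$. Then
\begin{equation}\label{prod}
x*y=x\odot y+x\tl y+y\tl x,
\end{equation}
and
\begin{equation}\label{contr}
x\tl y=0\ \text{ for }x\in\h_0,\qquad (x\odot x')\tl y=\la x,y\ra x'+\la x',y\ra x .
\end{equation}
These operations, and the inner product, are extended bilinearly to the complexification of $\h$.

The law of $(X_0,W)$ is translation invariant, so translation by $y\in\T^d$ defines an orthogonal map $\tau_y$ of $\h_0$. The rule $\tau_y(x\odot x')=\tau_yx\odot\tau_yx'$ extends it to an orthogonal map of $\h$ that preserves $\theta$. Call a field $U$ with components in $\h$ \emph{homogeneous} if $U(\cdot+y)=\tau_yU$ for all $y$. Products and Fourier multipliers preserve homogeneity. For a homogeneous field, $|U(x)|$ is constant, and hence
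\begin{equation}\label{key}
\|U\|_{L^\infty}=\|U\|_{L^2}.
\end{equation}

Let $\mathscr H$ be the closed subspace of homogeneous fields in $L^2(\T^d;\h^d)$. Let $Z(t,x)$ be the random vector $z_t(x)$, regarded as an element of $\h_0^d$. By $(\mathbf A_2)$, $Z\in C([0,T];\mathscr H)\cap L^2([0,T];H^1)$.

\begin{proposition}\label{global}
The equation $U=Z+\cB(U,U)$ has a solution in $C([0,T];\mathscr H)\cap L^2([0,T];H^1)$. In particular $U$ is bounded, and so $U\in\bX$.
\end{proposition}

\begin{proof}
In this proof $\|\cdot\|$ is the norm of $L^2(\T^d)$. By \eqref{key}, $\|U\circledast U'\|\lesssim\|U\|\|U'\|$ on $\mathscr H$. Therefore
\[
\|\cB(U,U')(t)\|\lesssim\int_0^t(t-s)^{-1/2}\|U(s)\|\|U'(s)\|\,ds .
\]
The contraction principle gives a local solution in $\mathscr H$, which can be continued as long as $\|U(t)\|$ stays bounded.

Let $V=U-Z$. By \eqref{heat}, $V$ is square integrable in time with values in $H^1$, and
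\[
\tfrac12\tfrac d{dt}\|V\|^2+\nu\|\nabla V\|^2=b(Z+V,Z+V,V).
\]
The term $b(V,V,V)$ vanishes. By \eqref{key}, the other three terms are bounded in total by $3\sqrt2\,(2\|Z\|\|V\|+\|Z\|^2)\|\nabla V\|$. Young's inequality and Gronwall's lemma then bound $V$ on $[0,T]$.
\end{proof}

\subsection{The response equation}
Let $\mathcal T(C,R,R')$ be the double integral in \eqref{DR}, with $M$ formed from $(C,R)$ and with $R'$ as the last factor. It is trilinear. We have
\[
\int_s^{t'}\frac{|k|\,dr}{\sqrt{t'-r}\,(1+|k|\sqrt{r-s})}\le\pi,\qquad (1+|k|\sqrt T)e^{-\nu|k|^2\sigma}\lesssim\sigma^{-1/2}\quad(0<\sigma\le T).
\]
Together with \eqref{MF}, these give
\begin{equation}\label{tri}
[\mathcal T(C,R,R')](t,s)\lesssim\int_s^t(t-t')^{-1/2}\sup_{s\le r\le t'}\big\{[C](t',r)\,[R](t',r)\,[R'](r,s)\big\}\,dt' .
\end{equation}

\begin{lemma}\label{resp}
For every admissible $C$, equation \eqref{DR} has exactly one admissible solution $R$.
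\end{lemma}

\begin{proof}
Use the norm $\|R\|_\lambda=\sup_{s\le t}e^{-\lambda(t-s)}[R](t,s)$. Since $e^{\lambda(t'-r)}e^{\lambda(r-s)}=e^{\lambda(t'-s)}$, estimate \eqref{tri} yields
\[
\|\mathcal T(C,R,R')\|_\lambda\lesssim\lambda^{-1/2}\,\sup[C]\;\|R\|_\lambda\|R'\|_\lambda .
\]
The first term of \eqref{DR} has norm bounded independently of $\lambda\ge0$. So on any sufficiently large ball, the right side of \eqref{DR} is a contraction once $\lambda$ is large. This gives existence. Two admissible solutions lie in one such ball for all $\lambda$, which gives uniqueness.
\end{proof}

\subsection{Proof of Theorem \ref{th1}}
\textbf{Step 1. The memory term.} Let $U$ be given by Proposition \ref{global}. Since $\tau_y\hat U(k)=e^{\ii k\cdot y}\hat U(k)$, we can define $C$ by
\[
\la\hat U_j(k,t),\hat U_l(k',s)\ra=\delta_{k+k',0}\,C_{jl}(k,t,s).
\]
By the Cauchy--Schwarz inequality, $[C](t,s)\le\|U(t)\|_{L^2}\|U(s)\|_{L^2}$, so $C$ is admissible. Let $R$ be given by Lemma \ref{resp}, and define $M$ and $F$ accordingly.

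By \eqref{prod} and the symmetry of $P_{ijl}$ in $j,l$,
\[
-\Pi\Div(U\circledast U)=H+\mathcal K(U),
\]
where
\begin{align*}
\hat H_i(k)&=-\tfrac{\ii}2P_{ijl}(k)\sum_{p+q=k}\hat U_j(p)\odot\hat U_l(q),\\
\widehat{\mathcal K(Y)}_i(k)&=-\ii P_{ijl}(k)\sum_{p+q=k}\hat Y_j(p)\tl\hat U_l(q).
\end{align*}
Regard $X_0$ and $W$ as fields with values in $\h_0^d$, and define $Y$ by
\begin{equation}\label{Y}
\hat Y(k,t)=R(k,t,0)\hat X_0(k)+\int_0^tR(k,t,s)\,d\hat W_s(k)+\int_0^tR(k,t,s)\hat H(k,s)\,ds .
\end{equation}
The field $H$ is a first derivative of a field bounded in $L^2$, and $|k|\|R(k,t,s)\|\lesssim(t-s)^{-1/2}$. Hence $Y$ is bounded in $L^2(\T^d)$ on $[0,T]$. Let $M\star Y$ have Fourier coefficients $\int_0^tM(k,t,s)\hat Y(k,s)ds$. Inserting \eqref{DR} into \eqref{Y} and using Fubini's theorem gives
\begin{equation}\label{Yeq}
Y=Z+\cD(H+M\star Y).
\end{equation}

Next we compute $\mathcal K(Y)$. The first two terms of \eqref{Y} lie in the complexification of $\h_0^d$, so by \eqref{contr} they do not contribute. For the third term, \eqref{contr} and the definition of $C$ give
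\[
\hat H_{j'}(p,s)\tl\hat U_l(q,t)=-\ii P_{j'i'l'}(p)\,C_{ll'}(q,t,s)\,\hat U_{i'}(p+q,s).
\]
Multiply by $-\ii P_{ijl}(k)R_{jj'}(p,t,s)$, sum over $p+q=k$, and integrate in $s$. The sums and the integral converge absolutely, as in \eqref{MF}. Comparing with \eqref{M}, we find
\begin{equation}\label{ons}
\mathcal K(Y)=M\star U .
\end{equation}

Put $D=U-Y$. We have $U=Z+\cD(H+\mathcal K(U))$. By \eqref{Yeq} and \eqref{ons},
\[
D=\cD\big(\mathcal K(D)+M\star D\big).
\]
Since $U$ is bounded, \eqref{MF} shows that
\[
\|D(t)\|_{L^2}\lesssim\int_0^t(t-s)^{-1/2}\sup_{r\le s}\|D(r)\|_{L^2}\,ds .
\]
The singular Gronwall lemma gives $D=0$. Thus $U=Y$ and $\mathcal K(U)=M\star U$.

\smallskip
\textbf{Step 2. Existence.} Let $I$ be an isonormal Gaussian process on $\h$ that equals the identity on $\h_0$, defined on an extension of the probability space. Set
\[
X=I(U),\qquad \eta=I(H).
\]
Then $X$ is Gaussian with covariance $C$. The field $H$ takes values in $S^2\h$, which is orthogonal to $\h_0$, so $\eta$ is independent of $(X_0,W)$. The formula for the inner product on $S^2\h$ shows that the covariance of $\eta$ is \eqref{F}. Moreover
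\begin{equation}\label{Xrep}
X=z-\cD\,\Pi\Div I(U\circledast U),
\end{equation}
so $X\in L^2(\Omega;\bS)$ by \eqref{heat}.

Applying $I$ to \eqref{Yeq} shows that $X$ solves \eqref{mf}. Applying it to \eqref{Y} gives
\begin{equation}\label{voc}
\hat X_t(k)=R(k,t,0)\hat X_0(k)+\int_0^tR(k,t,s)\,d\hat W_s(k)+\int_0^tR(k,t,s)\hat\eta_s(k)\,ds .
\end{equation}
The three terms are independent, and their covariances add up to \eqref{DC}.

For the energy balance, note that $X$ is adapted to the filtration $\sigma(X_0,\eta,W_s:s\le t)$, in which $W$ is a Wiener process. Apply It\^o's formula to $|\hat X_t(k)|^2$, take expectations, and sum over $k$. We have $M\star X+\eta=-I(\Pi\Div(U\circledast U))$, so these two terms contribute $2\int_0^tb(U,U,U)\,ds=0$. The sum converges because $U$ is bounded and belongs to $L^2([0,T];H^1)$. This proves \eqref{energy}.

\smallskip
\textbf{Step 3. Uniqueness.} Let $(C,R)$ and $(C',R')$ be admissible solutions of \eqref{DR}--\eqref{DC}. Let $\delta_C(t)$ and $\delta_R(t)$ be the suprema of $[C-C']$ and $[R-R']$ over all time arguments in $[0,t]$. Put $\delta=\delta_C+\delta_R$, which is bounded and nondecreasing. The constants below may depend on the two solutions. By \eqref{tri},
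\[
\delta_R(t)\lesssim\int_0^t(t-r)^{-1/2}\delta(r)\,dr .
\]
Now subtract the two versions of \eqref{DC} and sum over $k$. In the last term of \eqref{DC}, each response factor absorbs one power of $|k|$ from $F$. Using \eqref{MF} and its bilinear version, we get for $t_1,t_2\le t$
\[
[C-C'](t_1,t_2)\lesssim\delta_R(t)+\int_0^{t_1}\!\!\int_0^{t_2}\frac{\delta_C(r\vee r')}{\sqrt{t_1-r}\sqrt{t_2-r'}}\,dr'\,dr .
\]
Since $\delta_C(r\vee r')\le\delta(r)+\delta(r')$, it follows that $\delta(t)\lesssim\int_0^t(t-r)^{-1/2}\delta(r)dr$. Hence $\delta=0$.

Finally, consider any solution of \eqref{mf}. Given its covariance, each Fourier mode solves a linear Volterra equation, whose only solution is \eqref{voc}. Therefore its covariance and response solve \eqref{DR}--\eqref{DC}, and they equal $(C,R)$. Formula \eqref{voc} then determines its law. \qed

\section{Proof of mean field limit}\label{s5}

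We show that $\bA_N$ has bounded size and converges to $\h$. We then transfer an approximation of $U$ from $\h$ to $\bA_N$.

\subsection{Convergence of the algebras}

\begin{lemma}\label{size}
There is $K_0$ such that $\bA_N$ has size at most $K_0$ with probability at least $1-e^{-N}$.
\end{lemma}

\begin{proof}
Let $x,y,w$ be unit vectors of $\bA_N$. Then $\theta(x,y,w)=N^{-2}\sum J_{abc}x^ay^bw^c$ is a linear combination of the independent entries of $J$, and the squares of the coefficients sum to at most $6/N$. Hence $\PP(|\theta(x,y,w)|>t)\le2e^{-cNt^2}$. The unit sphere has a $1/6$-net with at most $13^N$ points, and the norm of $\theta$ is at most twice its maximum over triples from the net. A union bound completes the proof.
\end{proof}

Fix an orthonormal basis $(e_j)$ of $\h_0$. Each $e_j$ is a standard normal variable determined by $(X_0,W)$. Let $g_j^a$ be the same function of $(X^a_0,W^a)$. The $g^a_j$ are independent standard normal variables, and $g_j=(g_j^a)_a$ is an element of $\bA_N$.

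A \emph{polynomial} $\sA$ is a formal finite linear combination of iterated $*$-products of the symbols $e_j$. We write $\sA$ also for its value in $\h$. We write $\sA^N=(\sA^{N,a})_a$ for its value in $\bA_N$ when each $e_j$ is replaced by $g_j$.

\begin{proposition}\label{conv}
The values of polynomials are dense in $\h$. For any polynomials $\sA_1,\dots,\sA_r$, the following hold.
\begin{enumerate}
\item[(i)] $\la\sA_i^N,\sA_j^N\ra\to\la\sA_i,\sA_j\ra$ in probability. For the Gaussian ensemble, the probability of a deviation larger than any fixed $\varepsilon>0$ is exponentially small in $N$.
\item[(ii)] The empirical law of the vectors $(\sA_1^{N,a},\dots,\sA_r^{N,a})$, $a\le N$, converges to the law of $(I(\sA_1),\dots,I(\sA_r))$. The convergence is in probability, for the quadratic Wasserstein distance on $\R^r$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1. A basis of trees.} Fix $m$ such that the polynomials involve only $e_1,\dots,e_m$. For $i\le j$ put
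\[
n(i,j)=m+\tfrac12j(j-1)+i .
\]
This is a bijection from such pairs onto $\{m+1,m+2,\dots\}$, and $n(i,j)>j$. Define recursively
\[
f_j=e_j\quad(j\le m),\qquad f_{n(i,j)}=\frac{f_i\odot f_j}{\sqrt{1+\delta_{ij}}}.
\]
These vectors are orthonormal. Their span is closed under $\odot$ and $\tl$, and hence under $*$. For $i\le j\le l$, the definition of $\theta$ gives
\begin{equation}\label{struct}
\theta(f_i,f_j,f_l)=\sqrt{1+\delta_{ij}}\;\mathbf 1_{\{l=n(i,j)\}} .
\end{equation}
Thus $f_i*f_j$ is a nonzero multiple of $f_{n(i,j)}$ plus a combination of earlier vectors. By induction, each $f_l$ is the value of a polynomial. Letting $m$ increase proves the density statement.

\smallskip
\textbf{Step 2. The Gaussian ensemble.} We build a matching orthonormal system in $\bA_N$. Only a fixed finite number of steps is needed, and $N$ is large.

Let $f_1^N,\dots,f_m^N$ be the Gram--Schmidt orthonormalization of $g_1,\dots,g_m$. Then go through the pairs $(i,j)$ in increasing order of $n(i,j)$. At the pair $(i,j)$, reveal the vector $f_i^N*f_j^N$. Let $f^N_{n(i,j)}$ be its normalized projection onto the orthogonal complement of $f^N_1,\dots,f^N_{n(i,j)-1}$.

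In any fixed orthonormal basis of $\bA_N$, the coefficients of $\theta$ indexed by unordered triples are independent centred Gaussians. The variance of a coefficient is $1/N$ times the number of permutations that fix its triple. Revealing the product of two basis vectors reveals exactly those coefficients whose triple contains that pair. Each pair is chosen using only earlier information. The following therefore holds by induction. Condition on $g_1,\dots,g_m$ and on the products revealed so far, and complete the vectors already constructed to an orthonormal basis. Then the coefficients whose triple contains no revealed pair are still independent and have their original laws.

Let $i\le j\le l$. No pair in this triple comes before $(i,j)$. There are three cases.
\begin{itemize}
\item If $l<n(i,j)$, then $\theta(f_i^N,f_j^N,f_l^N)$ is conditionally a centred Gaussian of variance at most $6/N$.
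\item If $l=n(i,j)$, it is the length of the projection defined above. This is the Euclidean norm of $N-l+1$ independent centred Gaussians of variance $(1+\delta_{ij})/N$.
\item If $l>n(i,j)$, it is zero, because $f^N_i*f^N_j$ lies in the span of $f_1^N,\dots,f^N_{n(i,j)}$.
\end{itemize}
So each coefficient converges to \eqref{struct}. Also $\la g_i,f^N_j\ra\to\delta_{ij}$ for $i,j\le m$. In all cases, a fixed deviation has exponentially small probability.

In both algebras, the product of the $i$th and $j$th vectors lies in the span of the first $n(i,j)$ vectors. Hence the coordinates of $\sA^N$ in $(f_l^N)$ are polynomial functions of finitely many of the above quantities, and the coordinates of $\sA$ in $(f_l)$ are the same functions of their limits. This proves (i) for the Gaussian ensemble.

The joint law of $(\sA_1^N,\dots,\sA_r^N)$ is invariant under $O(N)$. Given their Gram matrix, these vectors are thus a fixed configuration rotated by a Haar distributed matrix. A fixed block of such a matrix, multiplied by $\sqrt N$, converges in law to independent standard normals. Therefore, for fixed $n$,
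\begin{equation}\label{clt}
\big(\sA_1^{N,a},\dots,\sA_r^{N,a}\big)_{a\le n}\ \Longrightarrow\ n\text{ independent copies of }\big(I(\sA_1),\dots,I(\sA_r)\big).
\end{equation}

\smallskip
\textbf{Step 3. General couplings.} Consider a moment $\E\prod_i\mathsf B_i^{N,a_i}$, where the $\mathsf B_i$ are monomials containing $s$ products in total, and the root indices $a_i$ are fixed. Expand each product. The moment becomes $N^{-s}$ times a sum over $2s$ indices of the expectation of $s$ entries of $J$ and some entries of the $g_j$. These expectations are uniformly bounded.

Group the terms according to the pattern of equalities among all indices, including the roots. There are finitely many patterns. A pattern contributes only if every entry of $J$ in it occurs at least twice, so it contains $h\le s/2$ distinct entries.

Explore the monomials from their roots, visiting each product before its factors. At each product the outer index has already been seen. A repeated entry of $J$ brings no new index, and a new entry brings at most two. So the pattern has at most $2h\le s$ free indices, and it contributes $O(1)$.

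The contribution tends to zero unless there are exactly $s$ free indices. In that case every entry occurs exactly twice and has three distinct indices. The expectation over $J$ then equals one for every ensemble satisfying $(\mathbf A_1)$, and the expectation over the $g_j$ depends only on the pattern.

Thus all joint moments are bounded, and they differ by $o(1)$ from those of the Gaussian ensemble. For that ensemble, \eqref{clt} and the boundedness of higher moments give convergence of the moments. So the joint moments of the vectors in \eqref{clt} converge to the Gaussian ones for every ensemble.

Use this with $n=2$, together with exchangeability. It shows that every moment of the empirical law in (ii) converges in $L^2(\Omega)$ to the corresponding Gaussian moment. The second moments give (i). A Gaussian law is determined by its moments, so (ii) follows.
\end{proof}

\subsection{Proof of Theorems \ref{th2} and \ref{th3}}
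Let $\varepsilon\in(0,1)$. Implied constants below do not depend on $\varepsilon$.

\smallskip
\textbf{Step 1. Approximation in $\h$.} Put $\varphi_j=\la Z,e_j\ra$, and define
\[
Z^m=\sum_{j\le m}\varphi_je_j,\qquad z^{m}=I(Z^m),\qquad z^{N,m}=\sum_{j\le m}\varphi_jg_j .
\]
By dominated convergence, $Z^m\to Z$ in $\bX$. Since $z^m=\E[z\,|\,e_1,\dots,e_m]$, the martingale convergence theorem gives $z^m\to z$ in $L^2(\Omega;\bS)$.

By Propositions \ref{global} and \ref{conv}, we can choose $m$ and a finite sum $V=\sum_i\phi_i\sA_i$, with $\phi_i\in L^\varrho([0,T]\times\T^d;\R^d)$ and polynomials $\sA_i$, such that
\begin{equation}\label{choice}
\|U-V\|_{\bX}+\|Z-Z^m\|_{\bX}+\big(\E\|z-z^m\|_{\bS}^2\big)^{1/2}\le\varepsilon .
\end{equation}
Set $\tilde V=Z^m+\cB(V,V)$. By \eqref{bil} below, $\|\tilde V-V\|_{\bX}\lesssim\varepsilon$. Expanding by bilinearity, we can write
\[
\tilde V=\sum_i\psi_i\sA_i' .
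\]
This is a finite sum in which each polynomial $\sA'_i$ is some $e_j$ or some $\sA_j*\sA_l$. The coefficients $\psi_i$ are deterministic, belong to $\bS\cap L^\varrho$, and do not depend on the algebra.

\smallskip
\textbf{Step 2. Transfer to $\bA_N$.} Define $V^N$ and $\tilde V^N$ by evaluating the polynomials in $\bA_N$. Then, exactly,
\[
\tilde V^N=z^{N,m}+\cB(V^N,V^N).
\]
The norm in $\bX$ of a finite sum of this type is a continuous function of the Gram matrix of its polynomials. By Proposition \ref{conv}(i), with probability tending to one,
\begin{equation}\label{good1}
\|V^N\|_{\bX}\le\|U\|_{\bX}+2,\qquad\|\tilde V^N-V^N\|_{\bX}\lesssim\varepsilon .
\end{equation}

Jensen's inequality and Gaussian moment bounds give
\[
\E\|z^N-z^{N,m}\|_{\bX}^\varrho\lesssim\|Z-Z^m\|^\varrho_{\bX}\le\varepsilon^\varrho .
\]
As a function of the variables $g_j^a$, the norm $\|z^N-z^{N,m}\|_{\bX}$ is Lipschitz with constant at most $T^{1/\varrho}N^{-1/2}\sup|Z|$. By Gaussian concentration,
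\begin{equation}\label{good2}
\|z^N-z^{N,m}\|_{\bX}\lesssim\varepsilon
\end{equation}
outside an event of exponentially small probability.

Let $G_N$ be the event on which \eqref{good1} and \eqref{good2} hold and $\bA_N$ has size at most $K_0$. By Lemma \ref{size}, $\PP(G_N)\to1$. For the Gaussian ensemble, $\PP(G_N^c)$ is exponentially small. On $G_N$ we have
\[
\|z^N+\cB(V^N,V^N)-V^N\|_{\bX}\lesssim\varepsilon .
\]
The bounds $K_0$ and $\|U\|_{\bX}+2$ do not depend on $\varepsilon$. So for small $\varepsilon$, Lemma \ref{stab} applies. It shows that $G_N\subset\Omega_N$ and that
\begin{equation}\label{close}
\|X^N-V^N\|_{\bX}\lesssim\varepsilon\quad\text{on }G_N,
\end{equation}
where $X^N=(X^{N,a})_a$. Together with Lemma \ref{ws}, this proves Theorem \ref{th2}.

\smallskip
\textbf{Step 3. Empirical laws.} Let $\tilde{\mathcal S}^N$ be the empirical law of the components $\tilde V^{N,a}$, and let $\tilde\Gamma$ be the law of $I(\tilde V)$. Apply \eqref{heat} to each component. On $G_N$ this gives
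\[
\mathcal W_{2,\bS}(\mathcal S^N,\tilde{\mathcal S}^N)^2\lesssim\frac1N\sum_a\|z^a-z^{N,m,a}\|_{\bS}^2+\|X^N\circledast X^N-V^N\circledast V^N\|_{L^2([0,T]\times\T^d)}^2 .
\]
By the law of large numbers and \eqref{choice}, the first term is at most $2\varepsilon^2$ with probability tending to one. The second is $\lesssim\varepsilon^2$ by \eqref{good1} and \eqref{close}, because $\varrho\ge4$.

In the same way, \eqref{Xrep}, \eqref{heat} and \eqref{choice} give
\[
\mathcal W_{2,\bS}(\Gamma,\tilde\Gamma)^2\lesssim\E\|z-z^m\|_{\bS}^2+\|U\circledast U-V\circledast V\|^2_{L^2([0,T]\times\T^d)}\lesssim\varepsilon^2 .
\]

Finally, the map $\xi\mapsto\sum_i\psi_i\xi_i$ is Lipschitz from a Euclidean space to $\bS$. So Proposition \ref{conv}(ii) shows that $\mathcal W_{2,\bS}(\tilde{\mathcal S}^N,\tilde\Gamma)\to0$ in probability. Hence $\mathcal W_{2,\bS}(\mathcal S^N,\Gamma)\lesssim\varepsilon$ with probability tending to one. Since $\varepsilon$ is arbitrary, Theorem \ref{th3} follows. \qed

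\section{Appendix}

The following two lemmas are versions, for algebra valued fields, of classical results of Fabes, Jones and Rivi\`ere \cite{FJR} and of Serrin \cite{Se}. What matters for us is that the constants depend on the algebra only through its size.

\begin{lemma}\label{stab}
Let $\bA$ be an algebra of size at most $K$. For each $z\in\bX$, the equation $u=z+\cB(u,u)$ has at most one solution in $\bX$. For every $A>0$ there are $\varepsilon_0,L>0$, depending only on $A,K,d,\nu,T$, with the following property. If $\|V\|_{\bX}\le A$ and the residual $\rho=z+\cB(V,V)-V$ satisfies $\|\rho\|_{\bX}\le\varepsilon_0$, then a solution exists and $\|u-V\|_{\bX}\le L\|\rho\|_{\bX}$.
\end{lemma}

\begin{proof}
On $\R^d$, the kernel of $e^{\nu t\Delta}\Pi\Div$ is bounded by a constant times $(\sqrt{\nu t}+|x|)^{-d-1}$; see \cite[Chapter 11]{LR}. Let $\mathcal O_t$ be its periodization, and let $\varrho'$ be the exponent conjugate to $\varrho$. Then
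\[
\|\mathcal O_t\|_{L^{\varrho'}(\T^d)}\lesssim t^{-\frac12-\frac d{2\varrho}},\qquad 0<t\le T .
\]
Since $\varrho>d+2$, the right side belongs to $L^{\varrho'}([0,T])$.

Put $\|w\|_\lambda=\|e^{-\lambda t}w\|_{\bX}$. H\"older's inequality and Young's convolution inequality in space and time give
\begin{equation}\label{bil}
\|\cB(u,w)\|_\lambda\le K\kappa(\lambda)\|u\|_{\bX}\|w\|_\lambda ,
\end{equation}
where $\kappa(\lambda)$ is a constant times $\|e^{-\lambda t}\mathcal O_t\|_{L^{\varrho'}([0,T]\times\T^d)}$. In particular $\kappa(0)<\infty$, and $\kappa(\lambda)\to0$ as $\lambda\to\infty$.

The difference $w$ of two solutions $u,u'$ satisfies $w=\cB(u+u',w)$. Taking $\lambda$ large gives $w=0$.

For existence, choose $\lambda$ with $2K\kappa(\lambda)(A+1)\le\frac12$, and put $\varepsilon_0=e^{-\lambda T}/2$. On the ball $\|w\|_\lambda\le2\|\rho\|_{\bX}$ we have $\|w\|_{\bX}\le1$. By \eqref{bil}, the map $w\mapsto\rho+2\cB(V,w)+\cB(w,w)$ preserves this ball and is a contraction on it. Its fixed point gives the solution $u=V+w$, with $L=2e^{\lambda T}$.
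\end{proof}

\begin{lemma}\label{ws}
A regular solution of \eqref{sys} is a Leray--Hopf solution, and every Leray--Hopf solution with the same data equals it.
\end{lemma}

\begin{proof}
We work in $\bA_N$ and write $z$ for $z^N$. Let $u=z+v$ be a regular solution. Then $u\circledast u\in L^2$ in space and time, so $v\in\bS^N$ by \eqref{heat}. The energy identity for the heat equation and \eqref{cancel} give
\[
\tfrac12\|v_t\|_{L^2}^2+\nu\int_0^t\|\nabla v\|_{L^2}^2\,ds=\int_0^tb(u,z,v)\,ds .
\]
Thus $u$ is a Leray--Hopf solution.

Let $u'=z+v'$ be another one, so that the same relation holds for $v'$ with ``$\le$''. Put $r=2\varrho/(\varrho-2)$. Since $r\le2(d+2)/d$, interpolation gives $v'\in L^r([0,T]\times\T^d)$. Since $r\le\varrho$, the fields $u$ and $u'$ lie in this space too.

Test each equation with a spatial mollification of the other solution. In the term $b(u',v',\cdot)$, integrate by parts before removing the mollification. This yields
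\[
\la v_t,v'_t\ra_{L^2}+2\nu\int_0^t\la\nabla v,\nabla v'\ra_{L^2}\,ds=\int_0^t\big\{b(u,u,v')+b(u',z,v)-b(u',v,v')\big\}ds .
\]
The passage to the limit is justified because, in each term, the first argument is in $L^r$, the second is in $L^\varrho$, and the gradient of the third is in $L^2$.

Let $w=v'-v$. Add the two energy relations, subtract the last identity, and use $b(w,v,v)=0$. We obtain
\[
\tfrac12\|w_t\|_{L^2}^2+\nu\int_0^t\|\nabla w\|_{L^2}^2\,ds\le\int_0^tb(w,u,w)\,ds .
\]
By the H\"older, Gagliardo--Nirenberg and Young inequalities, with constants $c,c'$ that may depend on $J$,
\[
|b(w,u,w)|\le c\|u\|_{L^\varrho}\|w\|_{L^2}^{1-d/\varrho}\|\nabla w\|_{L^2}^{1+d/\varrho}\le\nu\|\nabla w\|_{L^2}^2+c'\|u\|_{L^\varrho}^{2\varrho/(\varrho-d)}\|w\|_{L^2}^2 .
\]
Since $2\varrho/(\varrho-d)\le\varrho$, the last coefficient is integrable in time. Gronwall's lemma gives $w=0$.
\end{proof}

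\begin{thebibliography}{99}

\bibitem{BPFS} C. Bardos, P. Penel, U. Frisch, P.-L. Sulem, Modified dissipativity for a non-linear evolution equation arising in turbulence, \emph{Arch. Ration. Mech. Anal.} 71 (1979).

\bibitem{BLM} M. Bayati, M. Lelarge, A. Montanari, Universality in polytope phase transitions and message passing algorithms, \emph{Ann. Appl. Probab.} 25 (2015).

\bibitem{BM} M. Bayati, A. Montanari, The dynamics of message passing on dense graphs, with applications to compressed sensing, \emph{IEEE Trans. Inform. Theory} 57 (2011).

\bibitem{BDG} G. Ben Arous, A. Dembo, A. Guionnet, Cugliandolo--Kurchan equations for dynamics of spin-glasses, \emph{Probab. Theory Related Fields} 136 (2006).

\bibitem{Bo} E. Bolthausen, An iterative construction of solutions of the TAP equations for the Sherrington--Kirkpatrick model, \emph{Comm. Math. Phys.} 325 (2014).

\bibitem{BB} R. Bonnin, C. Bordenave, Freeness for tensors, preprint, 2024.

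\bibitem{BCKM} J.-P. Bouchaud, L. Cugliandolo, J. Kurchan, M. M\'ezard, Mode-coupling approximations, glass theory and disordered systems, \emph{Physica A} 226 (1996).

\bibitem{CCM} M. Celentano, C. Cheng, A. Montanari, The high-dimensional asymptotics of first order methods with random data, preprint, 2021.

\bibitem{CCRT} S. I. Chernyshenko, P. Constantin, J. C. Robinson, E. S. Titi, A posteriori regularity of the three-dimensional Navier--Stokes equations from numerical computations, \emph{J. Math. Phys.} 48 (2007).

\bibitem{DS} M. G. Delgadino, S. A. Smith, Mass generation for the two dimensional $O(N)$ linear sigma model in the large $N$ limit, arXiv:2601.19630.

\bibitem{EMS} A. El Alaoui, A. Montanari, M. Sellke, Optimization of mean-field spin glasses, \emph{Ann. Probab.} 49 (2021).

\bibitem{Ey} G. L. Eyink, Large-$N$ limit of the ``spherical model'' of turbulence, \emph{Phys. Rev. E} 49 (1994).

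\bibitem{FJR} E. B. Fabes, B. F. Jones, N. M. Rivi\`ere, The initial value problem for the Navier--Stokes equations with data in $L^p$, \emph{Arch. Ration. Mech. Anal.} 45 (1972).

\bibitem{FR} F. Flandoli, M. Romito, Partial regularity for the stochastic Navier--Stokes equations, \emph{Trans. Amer. Math. Soc.} 354 (2002).

\bibitem{FLB} U. Frisch, M. Lesieur, A. Brissaud, A Markovian random coupling model for turbulence, \emph{J. Fluid Mech.} 65 (1974).

\bibitem{GM} A. Guionnet, C. Mazza, Long time behaviour of the solution to non-linear Kraichnan equations, \emph{Probab. Theory Related Fields} 131 (2005).

\bibitem{HLL} W. Hong, S. Li, W. Liu, Mean field stochastic partial differential equations with nonlinear kernels, arXiv preprint, August 2025.

\bibitem{HLY} W. Hong, W. Liu, L. Yang, Mean-field stochastic PDEs: well-posedness and quantitative dimension-free propagation of chaos, arXiv:2607.17195.

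\bibitem{JP} C. Jones, L. Pesenti, Fourier analysis of iterative algorithms, preprint, 2024.

\bibitem{K59} R. H. Kraichnan, The structure of isotropic turbulence at very high Reynolds numbers, \emph{J. Fluid Mech.} 5 (1959).

\bibitem{K61} R. H. Kraichnan, Dynamics of nonlinear stochastic systems, \emph{J. Math. Phys.} 2 (1961).

\bibitem{K70} R. H. Kraichnan, Convergents to turbulence functions, \emph{J. Fluid Mech.} 41 (1970).

\bibitem{Le} C. E. Leith, Atmospheric predictability and two-dimensional turbulence, \emph{J. Atmos. Sci.} 28 (1971).

\bibitem{LR} P. G. Lemari\'e-Rieusset, \emph{Recent Developments in the Navier--Stokes Problem}, Chapman \& Hall/CRC, 2002.

\bibitem{MW} C.-Y. Mou, P. B. Weichman, Multicomponent turbulence, the spherical limit, and non-Kolmogorov spectra, \emph{Phys. Rev. E} 52 (1995).

\bibitem{Se} J. Serrin, The initial value problem for the Navier--Stokes equations, in \emph{Nonlinear Problems}, Univ. of Wisconsin Press, 1963.

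\bibitem{SSZZ} H. Shen, S. A. Smith, R. Zhu, X. Zhu, Large $N$ limit of the $O(N)$ linear sigma model via stochastic quantization, \emph{Ann. Probab.} 50 (2022).

\bibitem{Sz} A.-S. Sznitman, Topics in propagation of chaos, Lecture Notes in Math. 1464, Springer, 1991.

\bibitem{Tr} H. F. Trotter, Eigenvalue distributions of large Hermitian matrices; Wigner's semi-circle law and a theorem of Kac, Murdock, and Szeg\H{o}, \emph{Adv. Math.} 54 (1984).

\end{thebibliography}

\end{document}
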